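\documentclass[10pt]{amsart}

\usepackage{amssymb, amsthm, amsmath, mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{unnumberedremark}{Remark}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cZ{\mathcal{Z}}
\def\M{\mathcal{M}}
\def\Mbar{\overline{\mathcal{M}}}
\def\QQ{\mathbb{Q}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\UU{\mathbb{U}}
\def\VV{\mathbb{V}}
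\def\WW{\mathbb{W}}
\def\sS{\mathsf{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\title[Cusp forms and Griffiths groups]{Cusp forms and Griffiths groups of infinite rank on moduli spaces of smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $g\geq 17$ and $n\geq 10$, the Griffiths group of the moduli space $\M_{g,n}$ of smooth pointed curves over $\Qbar$ has infinite rank in codimension $g+5$, and that the Chow group over $\CC$ has uncountable rank in codimension $g+10$. Thus, with a fixed number of marked points and at a fixed distance above the tautological range, there are infinitely many independent cycles that cohomology does not see. The cycles are obtained from Heegner cycles through bielliptic curves. The main step is to prove that the odd cohomology classes obtained in the same way from elliptic cusp forms are not supported on the boundary. We reduce this to genus two, where a relation would produce a polynomial in the roots of a quintic that is forced to have a pole.
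\end{abstract}

\maketitle

\section*{Introduction}

The tautological ring $R^*(\M_{g,n})\subseteq \CH^*(\M_{g,n})$ of the moduli space of smooth pointed curves is finite-dimensional, and for $g\geq 1$ it vanishes in codimension $g$ and higher \cite{Looijenga,Ionel,GV}. It is now known for all but finitely many pairs $(g,n)$ whether it is the whole Chow ring; see \cite{Larson} for a survey. The next problem is to understand how large the rest of the Chow ring is, and what kinds of cycles it contains.

Graber and Pandharipande \cite{GP} found the first non-tautological algebraic cohomology class on an open moduli space, a bielliptic locus in $\M_{2,20}$, and van Zelm \cite{vZ} treated the bielliptic loci with $2g+n=24$. Arena, Canning, Clader, Haburcak, Li, Mok, and Tamborini \cite{ACC} used holomorphic forms to reach infinitely many pairs $(g,n)$, and Faro and Tamborini \cite{FT} extended their method to all but finitely many pairs with $g\geq 2$. These arguments detect a cycle through its cohomology class, so on a given moduli space they can only see a finite-dimensional quotient of the Chow ring.

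Less is known about the kernel of the cycle class map. Odd cohomology forces the Chow ring of $\Mbar_{g,n}$ over $\CC$ to be uncountable \cite{CLP}, but the odd classes constructed by gluing in large genus are supported on the boundary and say nothing about $\M_{g,n}$. Holomorphic forms on $\Mbar_{g,n}$ do survive on the interior, where they give rise to many zero-cycles. Those cycles, however, are algebraically trivial, and the argument needs transcendental points. Our main result concerns cycles over $\Qbar$ modulo algebraic equivalence. We write $\Griff^c$ for the group of homologically trivial cycles of codimension $c$ modulo algebraically trivial ones, and we take all cycle groups with rational coefficients.

\begin{customthm}{A}\label{thm:main}
Let $g\geq 2$ and $m\geq 0$ satisfy either $g+m\in\{13,14\}$ or $g+m\geq 17$, and let $n\geq 10+2m$. Then
\begin{enumerate}[label=(\roman*)]
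\item $\Griff^{g+m+5}(\M_{g,n})$ is infinite-dimensional over $\Qbar$, and
\item $\CH^{g+m+10}(\M_{g,n})$ has uncountable dimension over $\CC$.
\end{enumerate}
Here $\Qbar$ and $\CC$ are the base fields. Both statements also hold for $g=1$, $m=0$, and $n\geq 11$.
\end{customthm}

\begin{unnumberedremark}
With $m=0$, the theorem says that ten marked points suffice in every genus $g\geq 17$. With $m$ as large as possible, it says that the Chow ring of $\M_{g,n}$ over $\Qbar$ is not finitely generated, even modulo algebraic equivalence, whenever $g\geq 1$, $n\geq 10$, and $2g+n\geq 44$. The proof gives the same conclusions for $\Mbar_{g,n}$. In particular $\CH^6(\Mbar_{1,11})$ is infinite-dimensional, as Payne suggested it might be \cite{Payne}; see \cite[Section 6]{CKPPPS} for related predictions from Beilinson's conjectures.
\end{unnumberedremark}

\begin{unnumberedremark}
We obtain nothing for $n\leq 9$. In particular, we do not settle the case of $\M_g$, which is the one of greatest interest. The number ten enters because the first cusp form for $\SL_2(\ZZ)$ has weight twelve.
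\end{unnumberedremark}

The cycles in Theorem~\ref{thm:main} come from a correspondence. A pointed bielliptic curve determines a point of $\Mbar_{g,n}$, and its quotient determines a point of $\Mbar_{1,k-1}$. This gives a correspondence $\Gamma$ from $\Mbar_{1,k-1}$ to $\Mbar_{g,n}$; the integer $m$ is the number of pairs of marked points required to be conjugate. A cusp form $F$ of weight $k$ defines a holomorphic form $\omega_F$ on $\Mbar_{1,k-1}$, and the bulk of the paper is devoted to the following statement.

\begin{customthm}{B}\label{thm:odd}
Let $F$ be a nonzero cusp form of weight $k$ for $\SL_2(\ZZ)$. Let $g\geq 2$ and $m\geq 0$ satisfy either $g+m\in\{13,14\}$ or $g+m\geq 17$, and let $n\geq k-2+2m$. Then $\Gamma_*\omega_F$ has nonzero image in
\[
H^{2g+2m+k-3}(\M_{g,n},\CC).
\]
\end{customthm}

As in \cite{GP,vZ,ACC}, we pull back along a gluing map. Those papers use curves made of two copies of one component, on which a double cover locus restricts to a diagonal. This does not help here, because the pushforward of a holomorphic form of positive degree along the diagonal of a genus-one moduli space vanishes on the interior. We use instead irreducible curves of geometric genus two. This turns Theorem~\ref{thm:odd} into the nonvanishing of a class in $H^3(\M_2,\WW)$, for a local system $\WW$ whose weight grows with $g+m$. If that class were zero, Hodge theory would supply a meromorphic Siegel modular form with a prescribed residue along the bielliptic divisor. Evaluating it on the curves $y^2=f(x)$ and clearing the denominator would give a polynomial in the roots of $f$. We compute the restriction of this polynomial to the bielliptic locus and find that it has a pole when $g+m\geq 17$.

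Theorem~\ref{thm:main} follows from the case $k=12$, by applying $\Gamma$ to Heegner cycles and to points. For Heegner cycles we adapt to open varieties the method of Schoen \cite{Schoen}, which Lilienfeldt \cite{Lilienfeldt} extended to Kuga--Sato varieties of higher dimension. For points we use the argument of Bloch and Srinivas \cite{BS}.

\section{Preliminaries on bielliptic correspondences}
\label{sec:prelim}

In this section, we define $\Gamma$ and reduce Theorem~\ref{thm:odd} to a statement about $\M_2$. Cohomology has rational coefficients, extended to $\CC$ when differential forms are involved. A class in $H^j(X)$, with $X$ smooth, is called \emph{pure} if it lies in $W_jH^j(X)$. We use the following consequence of \cite{Deligne71,Deligne74}.

\begin{fact}\label{fact:pure}
Let $D$ be a divisor in a smooth Deligne--Mumford stack $X$ with quasi-projective coarse space, and suppose that the normalization $\widetilde D$ is smooth. Then the sequence
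\[
W_{j-2}H^{j-2}(\widetilde D)\rightarrow W_jH^j(X)\rightarrow W_jH^j(X\smallsetminus D)\rightarrow 0
\]
is exact.
\end{fact}

\subsection{The correspondence}

Fix $g\geq 2$, $m\geq 0$, an even integer $k\geq 12$, and $n\geq k-2+2m$. Let $\A$ be the stack of admissible double covers $\pi\colon S\to T$, where $S$ has genus $g$ and $T$ has genus one, together with an ordering $x_1,\dots,x_{2g-2}$ of the smooth ramification points and $n-m$ ordered pairs of conjugate points \cite{SvZ}. It is smooth and proper, and it is finite over $\Mbar_{1,2g-2+n-m}$ by the map recording the marked target. Let $p_1,\dots,p_{n-2m}$ be the first points of the last $n-2m$ pairs.

\begin{definition}
Let $\phi\colon \A\to\Mbar_{g,n}$ send a cover to the stabilization of $S$, marked by the first $m$ pairs and by $p_1,\dots,p_{n-2m}$. Let $\epsilon\colon\A\to\Mbar_{1,k-1}$ send it to the stabilization of $(T;\pi(p_1),\dots,\pi(p_{k-2}),\pi(x_1))$. We set $\Gamma=(\epsilon,\phi)_*[\A]$.
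\end{definition}

The correspondence $\Gamma$ is defined over $\QQ$, and $\Gamma_*=\phi_*\epsilon^*$ raises codimension by $g+m-1$. For a cusp form $F$ of weight $k$, the form
\[
\omega_F=F(\tau)\,d\tau\wedge d(z_1-z_{k-1})\wedge\dots\wedge d(z_{k-2}-z_{k-1}),
\]
in which the $z_j$ are the marked points on $\CC/(\ZZ+\ZZ\tau)$, extends to a holomorphic form of top degree on $\Mbar_{1,k-1}$ \cite[Section 2]{FP}.

\subsection{Powers of the genus-two curve}

Set
\[
b=g+m-2,\qquad N=2b+k-2,\qquad e=n-2m-k+2,
\]
so that $N+e=n+2(g-2)$ and $\Gamma_*\omega_F$ has degree $N+3$. Let $\cC\to\M_2$ be the universal curve, $\cC^j$ its $j$th fiber power, and $\VV$ the local system with fibers $H^1(C)$. The polarization gives a tensor in $\VV^{\otimes 2}$, and inserting it in any two positions gives a map $\VV^{\otimes N-2}(-1)\to\VV^{\otimes N}$. We denote by $\WW$ the quotient of $\VV^{\otimes N}$ by the images of all of these maps.

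On $\cC^j$, let $\sigma_i$ be the hyperelliptic involution of the $i$th factor, $\psi_i$ the relative canonical class of that factor, and $D_{ii'}$ the diagonals. On $\cC$, the Weierstrass divisor has class $3\psi$, and $\psi^2=0$. The anti-invariant part of the derived pushforward of $\QQ$ from $\cC$ to $\M_2$ is $\VV[-1]$, and the invariant part is freely generated by $1$ and $\psi$. So the part of $H^{N+3}(\cC^N)$ on which every $\sigma_i$ acts by $-1$ is $H^3(\M_2,\VV^{\otimes N})$. We define
\[
P\colon H^{N+3}(\cC^{N+e})\longrightarrow H^3(\M_2,\WW)
\]
as follows: multiply by $\psi_{N+1}\cdots\psi_{N+e}$, push forward to $\cC^N$, apply $\prod_{i\leq N}\frac12(1-\sigma_i)$, and project to $\WW$.

\begin{lemma}\label{lem:P}
The map $P$ vanishes on all multiples of the classes $\psi_i$ and $[D_{ij}]$.
\end{lemma}

\begin{proof}
Multiples of $\psi_i$ with $i>N$ are killed because $\psi_i^2=0$. If $i\leq N$, a multiple of $\psi_i$ is pushed forward from the locus where the $i$th point is a Weierstrass point. It is therefore $\sigma_i$-invariant, and again it is killed.

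Now consider $[D_{ij}]\alpha$ with $i<j$. We may assume that $\alpha$ is pulled back under the map forgetting the $j$th point. If $j>N$, then multiplying by $\psi_j$ and forgetting that point gives $\psi_i\alpha$, and we are in the previous case. If $j\leq N$, applying $\frac12(1-\sigma_j)$ gives $\delta\alpha$, where $\delta=\frac12([D_{ij}]-\sigma_j[D_{ij}])$. The class $\delta$ is anti-invariant under both $\sigma_i$ and $\sigma_j$, and it is the polarization tensor. Applying $\frac12(1-\sigma_i)$ then replaces $\alpha$ by its $\sigma_i$-invariant part $\alpha'+\psi_i\alpha''$, where $\alpha'$ and $\alpha''$ involve neither point. The term $\delta\alpha'$ vanishes in $\WW$, and the other term is a multiple of $\psi_i$.
\end{proof}

Let $\B$ be the stack of pairs $(C,\iota)$, where $C$ is a smooth curve of genus two and $\iota$ is an involution whose quotient $E$ has genus one. The map $\beta\colon\B\to\M_2$ is finite, and its image is a divisor $\cH$. The $H^1\otimes H^1$ component of the graph of $\iota$ is a flat section $[\iota]$ of $\VV^{\otimes 2}$ over $\B$. Writing $E=\CC/(\ZZ+\ZZ\tau)$ and viewing $dz$ as an element of $H^1(E)\subseteq H^1(C)$, we define
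\[
\rho_F=F(\tau)\,d\tau\otimes[\iota]^{\otimes b}\otimes (dz)^{\otimes k-2}.
\]
This is a closed one-form on $\B$ with values in $\WW$, and we use the same symbol for its class in $H^1(\B,\WW)$.

\subsection{Restriction to nodal curves}

Let
\[
\xi\colon \M_{2,N+e}\longrightarrow\Mbar_{g,n}
\]
be the map that glues the first $2(g-2)$ marked points in consecutive pairs.

\begin{lemma}\label{lem:restriction}
The class $\xi^*\Gamma_*\omega_F$ is the restriction of a pure class $\theta\in H^{N+3}(\cC^{N+e})$ such that $P(\theta)=c\,\beta_*\rho_F$ for a constant $c\neq 0$.
\end{lemma}

\begin{proof}
Let $\A_\xi$ be the fiber product of $\xi$ and $\phi$. Then $\xi^*\Gamma_*\omega_F$ is the pushforward of $\epsilon^*\omega_F\cap\xi^![\A]$, where the refined pullback $\xi^![\A]$ is a cycle on $\A_\xi$ of dimension $\dim\A-(g-2)=g+n-m$. Let $\A_\xi^\circ$ be the open subset on which $T$ has a smooth component $E$ of genus one. A subvariety of the complement is sent by $\epsilon$ into the boundary of $\Mbar_{1,k-1}$. The top form $\omega_F$ pulls back to zero on a resolution of such a subvariety, so only $\A_\xi^\circ$ contributes.

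Consider a point of $\A_\xi^\circ$. The curve $T$ is the union of $E$ and some rational trees. The only non-rational component of $S$ is a smooth curve $C$ of genus two, so $C\to E$ is a double cover; call its involution $\iota$. Each of the $g-2$ nodes of the stabilization arises by contracting the preimage of a tree, this preimage being connected and meeting $C$ in two points. Those two points are conjugate under $\iota$, and the tree contains at least two marked branch points. Each of the two branch points of $C\to E$ is either a marked branch point or the root of a tree containing an odd number of them. This accounts for all $2g-2$ marked branch points, so these trees contain exactly two and exactly one of them, respectively, and the other trees contain none.

The $n$ marked points have distinct smooth images in the stabilization. Hence, of the remaining $n-m$ markings of $T$, a tree of the first kind carries none, a tree of the second kind at most one, and any other tree at most two. Every tree is thus a single three-pointed component, and has no moduli.

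Let $\B'\to\B$ be the double cover given by the choice of a fixed point $u_0$ of $\iota$. Put $Z=\B'\times_{\M_2}\cC^{b+n-2m}$, and define a finite map $\gamma\colon Z\to\cC^{N+e}$ by
\[
(u_1,\dots,u_b,p_1,\dots,p_{n-2m})\longmapsto(u_1,\iota u_1,\dots,u_b,\iota u_b,p_1,\dots,p_{n-2m}).
\]
We have shown that $\A_\xi^\circ\to\cC^{N+e}$ factors through a quasi-finite map to $Z$, where $u_0$ is the fixed point whose marked branch point has the smaller label. Moreover $\A_\xi^\circ$ is nonempty, as one sees by joining $u_i$ to $\iota u_i$ by a rational bridge for $1\leq i\leq g-2$. Since $\dim Z=g+n-m$, every component of $\A_\xi^\circ$ has the expected dimension, and it occurs in $\xi^![\A]$ with positive multiplicity. On each component, $\epsilon^*\omega_F$ is the pullback of one of the forms
\[
\omega_i=F(\tau)\,d\tau\wedge\bigwedge_{j=1}^{k-2}d\bigl(z(p_j)-z(u_i)\bigr),\qquad 0\leq i\leq g-2,
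\]
according to the position of $x_1$. We may therefore take $\theta=\sum_i c_i\gamma_*\omega_i$, where the $c_i$ are nonnegative and not all zero. This class is pure, because $\omega_F$ is pure on the $(k-2)$nd power of the universal elliptic curve.

Finally, we compute $P(\gamma_*\omega_i)$ on $\B'\times_{\M_2}\cC^{N+e}$, where the class is the product of $\omega_i$ with $b$ copies of the graph of $\iota$. The last $e$ points contribute the factor $2^e$. The hyperelliptic involution acts on $E$ by $z\mapsto a-z$ for some $a$, so anti-symmetrizing in $p_j$ replaces $d(z(p_j)-z(u_i))$ by $d(z(p_j)-a/2)$. The resulting form does not depend on $i$, and it represents $F(\tau)\,d\tau\otimes(dz)^{\otimes k-2}$. Anti-symmetrizing in the other points replaces each graph by $[\iota]$. Thus $P(\gamma_*\omega_i)=c'\beta_*\rho_F$ with $c'\neq 0$ independent of $i$.
\end{proof}

\begin{proposition}\label{prop:reduction}
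If $\Gamma_*\omega_F$ restricts to zero on $\M_{g,n}$, then $\beta_*\rho_F=0$ in $H^3(\M_2,\WW)$.
\end{proposition}

\begin{proof}
By Fact~\ref{fact:pure}, the class $\Gamma_*\omega_F$ is pushed forward from the normalization of the boundary. The image of $\xi$ meets only the $g-2$ branches of the boundary that contain it, so the excess intersection formula gives
\[
\xi^*\Gamma_*\omega_F=\sum_{i=1}^{g-2}(\psi_{2i-1}+\psi_{2i})\,\alpha_i,
\]
where the $\alpha_i$ are restricted from $\Mbar_{2,N+e}$. By Fact~\ref{fact:pure}, they extend to pure classes on $\cC^{N+e}$. Then $\theta-\sum(\psi_{2i-1}+\psi_{2i})\alpha_i$ is pure and vanishes away from the diagonals. By Fact~\ref{fact:pure} once more, it lies in the ideal generated by the $[D_{ij}]$. Lemma~\ref{lem:P} gives $P(\theta)=0$, and we conclude by Lemma~\ref{lem:restriction}.
\end{proof}

\section{Cusp forms and the cohomology of \texorpdfstring{$\M_2$}{M2}}
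\label{sec:genus2}

In this section, we prove the nonvanishing statement that Proposition~\ref{prop:reduction} calls for.

\begin{proposition}\label{prop:genus2}
Let $F\neq 0$, and suppose that $b\in\{11,12\}$ or $b\geq 15$. Then $\beta_*\rho_F\neq 0$ in $H^3(\M_2,\WW)$.
\end{proposition}

We need the description of the Hodge filtration on cohomology with coefficients \cite{Saito}.

\begin{fact}\label{fact:hodge}
Let $X$ be the complement of a normal crossings divisor $D$ in a smooth proper Deligne--Mumford stack $\overline X$. Let $\WW$ be a polarizable variation of Hodge structure on $X$ with unipotent local monodromy, and let $\DR=\Omega^\bullet_{\overline X}(\log D)\otimes\overline{\WW}$ be the de Rham complex of its canonical extension. Then $H^j(X,\WW)$ has a mixed Hodge structure, compatible with Gysin and residue maps, and $\mathbb H^j(\overline X,\Fil^p\DR)$ maps isomorphically onto $\Fil^pH^j(X,\WW)$.
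\end{fact}

The graded piece $\gr^p\DR$ has terms $\Omega^j(\log D)\otimes\gr^{p-j}\overline\WW$, and its differential $\overline\nabla$ is $\cO$-linear. We first construct a linear function on this complex. It is modeled on the BGG complex of \cite[Chapter VI]{FC}, although we use no results from there.

\subsection{A functional on the de Rham complex}

Let $\delta_0,\delta_1\subseteq\Mbar_2$ be the boundary divisors. Let $\Sigma\subseteq\Mbar_2$ be the union of the singular locus of $\delta_0$, the intersection $\overline\cH\cap\delta_0$, and the closure of the locus of smooth curves with more than two bielliptic involutions. It has codimension two. The divisor $\cH\smallsetminus\Sigma$ is smooth, and $\beta$ is an \'etale double cover over it.

Consider the curves
\[
y^2=f(x)=(x-e_1)\cdots(x-e_5).
\]
When no three of the $e_i$ are equal, such a curve is stable and irreducible. The resulting map to $\Mbar_2$ is smooth where the $e_i$ are distinct, and each hyperplane $e_i=e_j$ dominates $\delta_0$. We therefore have a morphism
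\[
\mu\colon O\longrightarrow\Mbar_2\smallsetminus(\delta_1\cup\Sigma)
\]
from an $S_5$-invariant open subset $O\subseteq\mathbb A^5$ whose complement has codimension at least two.

Put $\omega=dx/y$. Over $O$, the Hodge bundle $\EE=\gr^1\overline\VV$ has basis $\omega,x\omega$, and $\gr^0\overline\VV=\EE^\vee$. The bundle $\mu^*\Omega^1(\log\delta_0)$ of quadratic differentials has basis $\omega^2,x\omega^2,x^2\omega^2$. Up to a nonzero constant, which we suppress, the map $\overline\nabla\colon\EE\to\EE^\vee\otimes\Omega^1(\log\delta_0)$ is multiplication of differentials.

Define $\eta\colon\EE\to\cO$ by $\eta(\omega)=0$ and $\eta(x\omega)=1$, and let $\zeta\colon\EE^\vee\to\cO$ be evaluation on $\omega$. Extend both by zero to $\gr\overline\VV=\EE\oplus\EE^\vee$, and set
\[
v=(\eta\otimes\zeta-\zeta\otimes\eta)^{\otimes b}\otimes\eta^{\otimes k-2}.
\]
Since $\eta(\omega)=0$, each of $\eta\otimes\eta$, $\eta\otimes\zeta$, $\zeta\otimes\eta$, and $\zeta\otimes\zeta$ kills the polarization tensor. So $v$ descends to $\mu^*\gr^{b+k-2}\overline\WW$, and we can define
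\[
\ell\colon\mu^*\bigl(\Omega^2(\log\delta_0)\otimes\gr^{b+k-2}\overline\WW\bigr)\to\cO,\qquad
\ell(\alpha\otimes w)=v(w)\,\frac{\alpha\wedge\omega^2}{x^2\omega^2\wedge x\omega^2\wedge\omega^2}.
\]
This definition is unchanged by permutations of the $e_i$ and by translations of $x$.

\begin{lemma}\label{lem:closed}
The functional $\ell$ vanishes on the image of $\overline\nabla$.
\end{lemma}

\begin{proof}
We have $\eta\circ\overline\nabla=0$. For $\nu\in\EE$, we have $\zeta(\overline\nabla\nu)=\nu\omega\equiv\eta(\nu)\,x\omega^2$ modulo $\omega^2$. By the Leibniz rule,
\[
(\eta\otimes\zeta-\zeta\otimes\eta)\circ\overline\nabla\equiv(\eta\otimes\eta-\eta\otimes\eta)\,x\omega^2=0\pmod{\omega^2}.
\]
Hence $v\circ\overline\nabla$ takes values in the line spanned by $\omega^2$, and these values vanish after wedging with $\omega^2$.
\end{proof}

\subsection{The residue along the bielliptic divisor}

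A smooth genus-two curve is bielliptic exactly when an involution of $\mathbb P^1$ permutes its six branch points freely. Thus $\mu^{-1}(\cH)$ is the reduced divisor $\{R=0\}$, where $R$ is the product of
\[
h=(e_2-e_1)(e_3-e_1)-(e_4-e_1)(e_5-e_1)
\]
and the fourteen other quadrics obtained from it, up to sign, by permuting the $e_i$. Let $\rho$ be the trace of $\rho_F$ from $\B$ to $\cH\smallsetminus\Sigma$. Along $\{h=0\}$, the covector $dh$ is the pullback of a conormal vector to $\cH$, so $\ell(dh\wedge\rho)$ is a well-defined function on a dense open subset of $\{h=0\}$. It is invariant under translation, and we compute it at the point
\begin{equation}\label{eq:param}
(e_1,\dots,e_5)=(0,\;r^2/s,\;s,\;r^2/t,\;t).
\end{equation}

\begin{lemma}\label{lem:order}
For general $s$ and $t$, the function $(R/h)\cdot\ell(dh\wedge\rho)$ has order $13-b$ at $r=0$ if $b$ is odd, and order $14-b$ if $b$ is even.
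\end{lemma}

\begin{proof}
At the point \eqref{eq:param}, we have $f=x(x^2-Ax+r^2)(x^2-Bx+r^2)$, with $A=s+r^2/s$ and $B=t+r^2/t$. The two bielliptic involutions $\iota_\pm$ lift $x\mapsto r^2/x$. Their quotients are
\[
E_\pm\colon\ Y^2=(X-A)(X-B)(X\mp 2r),\qquad X=x+\frac{r^2}{x},\quad Y=\frac{(x\mp r)\,y}{x^2},
\]
and $dX/Y$ pulls back to $\nu_\pm=(x\pm r)\omega$.

The value of $F$ on the curve $Y^2=(X-a_1)(X-a_2)(X-a_3)$, with the differential $dX/Y$, is a nonzero, symmetric, translation-invariant polynomial $G(a_1,a_2,a_3)$, homogeneous of degree $k/2$. Put $G_\pm=G(A,B,\pm2r)$. Under the Kodaira--Spencer map, $d\tau$ is a constant multiple of $(dz)^2$. This remains true after pulling back to $C$, because $H^1(E)\to H^1(C)$ is flat and multiplies the pairing by two. Up to a nonzero constant, therefore,
\[
\rho=\sum_\pm G_\pm\;\nu_\pm^2\otimes[\iota_\pm]^{\otimes b}\otimes\nu_\pm^{\otimes k-2},
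\]
where $\nu_\pm^2$ is regarded as a covector on $\cH$. We now evaluate the factors one at a time.

First, $\eta(\nu_\pm)=1$. Since $\omega=(\nu_+-\nu_-)/2r$, we have $\iota_\pm^*\omega=\pm x\omega/r$. The value of $\eta\otimes\zeta-\zeta\otimes\eta$ on $[\iota_\pm]$ is a fixed nonzero multiple of $\eta(\iota_\pm^*\omega)=\pm1/r$.

Second, the conormal line of $\cH$ is spanned by the anti-invariant quadratic differential $\nu_+\nu_-=(x^2-r^2)\omega^2$, and
\[
\nu_+\nu_-\wedge\nu_\pm^2\wedge\omega^2=\pm2r\cdot x^2\omega^2\wedge x\omega^2\wedge\omega^2 .
\]

Third, by Rauch's variational formula, a covector $p(x)\omega^2$ takes the value $p(e_i)/f'(e_i)$ on $\partial/\partial e_i$, up to a nonzero constant. For $\nu_+\nu_-$ and $i=3$, this value is
\[
\frac{e_3(e_3-e_2)}{e_3(e_3-e_2)(e_3-e_4)(e_3-e_5)}=\frac1{(s-r^2/t)(s-t)},
\]
while $\partial h/\partial e_3=r^2/s$. So $dh$ is $r^2\nu_+\nu_-$ times a function that is a unit at $r=0$.

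Fourth, nine of the factors of $R$ take the value $\pm st$ at $r=0$. The other six are
\[
(e_j-e_i)\,s-(e_l-e_i)\,t+O(r^4),\qquad\{i,j,l\}=\{1,2,4\}.
\]
One of these is $h$. In the remaining five, the coefficients of $r^2$ are
\[
\frac st-\frac ts,\qquad \frac ts-2,\qquad 2-\frac st,\qquad \pm\Bigl(\frac st+\frac ts-1\Bigr).
\]
So $R/h$ has order ten.

Multiplying these contributions, we obtain
\[
(R/h)\cdot\ell(dh\wedge\rho)=(\text{unit})\cdot r^{13-b}\bigl(G_+-(-1)^bG_-\bigr).
\]
The last factor is $2G(s,t,0)+O(r)$ for odd $b$, and $4r\,\partial_3G(s,t,0)+O(r^2)$ for even $b$. The polynomial $\partial_3G$ is nonzero because $G$ is symmetric and nonconstant. Both $G$ and $\partial_3G$ are translation-invariant, so neither vanishes at a general point $(s,t,0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:genus2}]
Suppose that $\beta_*\rho_F=0$, and consider the exact sequence
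\[
H^2(\M_2\smallsetminus\cH,\WW)\xrightarrow{\ \mathrm{Res}\ }H^1(\cH\smallsetminus\Sigma,\WW)(-1)\longrightarrow H^3(\M_2\smallsetminus\Sigma,\WW).
\]
The form $\rho$ has logarithmic poles at infinity and takes values in $\Fil^{b+k-2}$, so its class lies in $\Fil^{b+k-1}H^1(\cH\smallsetminus\Sigma,\WW)$. By strictness, it is the residue of a class $\chi\in\Fil^{b+k}H^2(\M_2\smallsetminus\cH,\WW)$.

Choose a normal crossings compactification $\overline X\to\Mbar_2$ of $\M_2\smallsetminus\cH$ that is an isomorphism away from $\delta_1\cup\Sigma$. By Fact~\ref{fact:hodge}, the class $\chi$ lifts to $\mathbb H^2(\overline X,\Fil^{b+k}\DR)$. By Lemma~\ref{lem:closed}, the functional $\ell$ defines a morphism of complexes
\[
\mu^*\gr^{b+k}\DR\longrightarrow R^{-1}\cO_O[-2].
\]
The image of $\chi$ is thus a function $\Phi/R$, with $\Phi$ regular on $O$. Since the complement of $O$ has codimension at least two, $\Phi$ is a polynomial in $e_1,\dots,e_5$. The construction is $S_5$-invariant, so $\Phi$ is symmetric up to sign.

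We claim that
\begin{equation}\label{eq:Phi}
\Phi=(R/h)\cdot\ell(dh\wedge\rho)\qquad\text{on }\{h=0\}.
\end{equation}
Apply Fact~\ref{fact:hodge} to the strict transform of $\cH$. It shows that the residue of the lift of $\chi$ equals the class of $\rho$ already in $\mathbb H^1(\Fil^{b+k-1}\DR)$. Near a general point of $\cH$, with local equation $h'$, the image of $\chi$ in the graded complex is therefore represented by a section $\frac{dh'}{h'}\wedge\rho'+\rho''$. Here $\rho'$ and $\rho''$ are regular, and $\rho'|_\cH$ agrees with $\rho$ modulo the image of $\overline\nabla$. By Lemma~\ref{lem:closed}, this ambiguity does not affect $\ell(dh'\wedge\rho')$, which proves \eqref{eq:Phi}.

If $b\geq 15$, then the right side of \eqref{eq:Phi} has a pole at $r=0$ by Lemma~\ref{lem:order}. This is impossible, since $\Phi$ is a polynomial.

If $b=11$ or $12$, the right side vanishes to order exactly one in $r^2$, and the same holds on every translate of \eqref{eq:param}. Then $\Phi$ vanishes on the subspace $e_1=e_2=e_4$, and $d\Phi$ is a nonzero conormal vector at its general point. The permutations of $e_1,e_2,e_4$ preserve this vector up to sign. But they act irreducibly on the two-dimensional conormal space, so this too is impossible.
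\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Combine Propositions~\ref{prop:reduction} and~\ref{prop:genus2}, with $b=g+m-2$.
\end{proof}

\begin{remark}
The Hodge structure that we have found matches the endoscopic cohomology of the moduli space of abelian surfaces, conjectured in \cite{FvdG} and described in \cite[Theorem 2.1]{Petersen}. For the local system of highest weight $(b+k-2,b)$, a Tate twist of the motive of cusp forms of weight $k$ occurs there in degree three, once for each eigenform of weight $2b+k+2$. What Proposition~\ref{prop:genus2} adds is that one particular such class, the one that extends to higher genus through the bielliptic locus, is nonzero on $\M_2$. We do not claim that our range of $b$ is optimal.
\end{remark}

\section{Homologically trivial non-tautological cycles}
\label{sec:cycles}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:odd}. Let $\Delta$ be the cusp form of weight twelve. The Hodge structure $H^{11}(\Mbar_{1,11})$ is two-dimensional, with basis $\omega_\Delta,\overline{\omega}_\Delta$ over $\CC$, and the corresponding Galois representation is the one attached to $\Delta$ \cite[Section 2]{FP}. In particular, it is irreducible. We write $\sS=H^{11}(\Mbar_{1,11})(6)$.

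\subsection{Heegner cycles in genus one}

Let $\mathcal R$ be the abelian category whose objects are rational mixed Hodge structures $M$ with a continuous action of one open subgroup of $\Gal(\Qbar/\QQ)$ on all of the spaces $M\otimes\QQ_\ell$. Its morphisms are the morphisms of Hodge structures that are equivariant for some open subgroup. If $y$ is a homologically trivial cycle of codimension $c$ on a smooth projective variety $X$ over $\Qbar$, then the classes in $H^{2c-1}(X\smallsetminus|y|)(c)$ whose residue is a multiple of $y$ define an extension
\[
\AJ(y)\in\operatorname{Ext}^1_{\mathcal R}\bigl(\QQ,H^{2c-1}(X)(c)\bigr).
\]
This Abel--Jacobi map is additive, factors through rational equivalence, and is compatible with correspondences \cite[Section 9]{Jannsen}, \cite{Huber}. It applies to moduli spaces of stable curves and to their normalized boundaries, since their coarse spaces are quotients of smooth projective varieties by finite groups \cite{BP}.

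Let $f\geq 2$ be an integer, and let $E$ be an elliptic curve over $\Qbar$ whose endomorphism ring is generated by an element $\alpha$ with $\alpha^2=-f^2$. We define a cycle $z(E,\alpha)$ of codimension six on $\Mbar_{1,11}$ as the closure of the locus of pointed curves
\[
(E;P_1,\alpha P_1,\dots,P_5,\alpha P_5,0).
\]
It is defined over the maximal abelian extension $\QQ(i)^{\mathrm{ab}}$. The next lemma, which plays bounded torsion against small periods, follows the strategy of \cite{Schoen}.

\begin{lemma}\label{lem:heegner}
Fix an odd prime $q$. Let $f$ be prime to $q$, and let $0<r<q$ satisfy $q\mid r^2+f^2$. Let $E$ and $E'$ be the elliptic curves with periods $\tau_0=fi$ and $\tau_1=(r+fi)/q$, and suppose that
\[
y=z(E,fi)-z(E',\pm fi)
\]
is homologically trivial. If $f$ is sufficiently large, then $\AJ(y)\neq 0$.
\end{lemma}

\begin{proof}
Suppose that $\AJ(y)=0$. Then there is a rational class $s\in H^{11}(\Mbar_{1,11}\smallsetminus|y|)(6)$ with residue $y$ that lies in $\Fil^0$ and is fixed by an open subgroup of the Galois group. For weight reasons, no nonzero vector of $\sS\otimes\QQ_\ell$ is fixed by an open subgroup. Hence $s$ is fixed by all of $\mathcal G=\Gal(\Qbar/\QQ(i)^{\mathrm{ab}})$.

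Let $Y=\M_{1,1}$, let $Y'=Y\smallsetminus\{E,E'\}$, and let $\UU$ be the local system with fibers $\Sym^{10}H^1(5)$, with its standard lattice. Restrict $s$ to the preimage of $Y'$, push it forward to the tenth power of the universal elliptic curve, take the part that is anti-invariant under each inversion, and symmetrize. We obtain a $\mathcal G$-invariant rational class
\[
s'\in\Fil^0H^1(Y',\UU(1)).
\]
The $H^1\otimes H^1$ components of the graphs of the two endomorphisms correspond, up to sign, to the quadratic polynomials
\[
Q_0(\tau)=\tau^2+f^2,\qquad Q_1(\tau)=q\tau^2-2r\tau+(r^2+f^2)/q .
\]
Let $\gamma$ be the sum of the vertical rays from $\tau_0$ and $\tau_1$ to $i\infty$, with coefficients $Q_0^5$ and $\pm Q_1^5$. By Poincar\'e duality, it defines an integral class in $H^1(Y',\UU(1))$. For the right choice of sign, and after multiplying $s'$ by a constant independent of $f$, the classes $s'$ and $\gamma$ have the same residues. So $u=s'-\gamma$ lies in $H^1(Y,\UU(1))$.

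The Hecke operators split $H^1(Y,\UU(1))$ into a copy of $\sS$ and an Eisenstein line, compatibly with the Galois action. Let $u_0\in\sS$ be the projection of $u$, and let $\Lambda\subseteq\sS$ be the projection of the integral classes. For $\sigma\in\mathcal G$, the class $\sigma u-u=\gamma-\sigma\gamma$ is $\ell$-adically integral and has no residues. It therefore comes from an integral class on $Y$, so that $\sigma u_0-u_0\in\Lambda\otimes\ZZ_\ell$ for every $\ell$. In other words, $u_0$ defines a $\mathcal G$-invariant element of $\sS/\Lambda$.

By theorems of Serre and Swinnerton-Dyer \cite{Serre,SD}, the image of the $\ell$-adic representation of $\Delta$ is open for every $\ell$, and it contains $\SL_2(\ZZ_\ell)$ for almost every $\ell$. The group $\mathcal G$ contains the second derived subgroup of $\Gal(\Qbar/\QQ)$. Its image thus contains an open subgroup of $\SL_2(\ZZ_\ell)$ for every $\ell$, and the whole of $\SL_2(\ZZ_\ell)$ for almost every $\ell$. It follows that $(\sS/\Lambda)^{\mathcal G}$ is finite. Hence $u_0\in\frac1M\Lambda$ for an integer $M$ independent of $f$.

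We now pair with the class of $\Delta(\tau)\,d\tau\otimes(dz)^{10}$ in $\Fil^6H^1_c(Y',\UU)$. It pairs to zero with $s'$ and with the Eisenstein line, both of which lie in $\Fil^0$. By the Eichler--Shimura isomorphism, it maps $\frac1M\Lambda$ onto a lattice in $\CC$. Therefore
\[
I_0\pm I_1,\qquad\text{where } I_j=\int_{\tau_j}^{i\infty}\Delta(\tau)\,Q_j(\tau)^5\,d\tau,
\]
lies in a lattice independent of $f$. On the two rays, $Q_0(it)=f^2-t^2$ and $Q_1(r/q+it)=q(f^2/q^2-t^2)$ are real and of constant sign, and $\Delta(\tau)=e^{2\pi i\tau}(1+o(1))$ as $f\to\infty$. Consequently,
\[
|I_0|\sim Cf^5e^{-2\pi f},\qquad |I_1|\sim Cf^5e^{-2\pi f/q}
\]
for a constant $C>0$. So $I_0\pm I_1$ is nonzero for large $f$ and tends to zero, which is a contradiction.
\end{proof}

\subsection{Cycles on the interior}

A cycle that is trivial on $\M_{g,n}$ is equivalent to a cycle on the boundary, but that cycle need not be homologically trivial on the boundary. The following proof shows that this costs only finitely many dimensions.

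\begin{proposition}\label{prop:criterion}
Let $\Gamma$ be a correspondence from $\Mbar_{1,11}$ to $\Mbar_{g,n}$ that is defined over $\QQ$ and raises codimension by $d$. Suppose that $\Gamma_*\omega_\Delta$ has nonzero restriction to $\M_{g,n}$. Then $\Griff^{d+6}((\M_{g,n})_{\Qbar})$ is infinite-dimensional, and $\CH^{d+11}((\M_{g,n})_{\CC})$ has uncountable dimension.
\end{proposition}

\begin{proof}
Let $j\colon\widetilde D\to\Mbar_{g,n}$ be the normalization of the boundary. Let $\cZ$ be the vector space of cycles of codimension six on $\Mbar_{1,11}$ over $\Qbar$. Let $\cZ_0\subseteq\cZ$ consist of the homologically trivial cycles $y$ such that $\Gamma_*y$ is algebraically trivial on $\M_{g,n}$. By excision, each $y\in\cZ_0$ satisfies a relation
\begin{equation}\label{eq:relation}
\Gamma_*y=j_*w+\Psi_*a\qquad\text{in }\CH^{d+6}(\Mbar_{g,n}).
\end{equation}
Here $w$ is a cycle on $\widetilde D$, $a$ is a homologically trivial divisor on a smooth projective curve $T$, possibly disconnected, and $\Psi$ is a correspondence. Let $\cZ_1\subseteq\cZ_0$ be the subspace of those $y$ for which $w$ can be chosen homologically trivial. Both subspaces are Galois-stable. The quotient $\cZ_0/\cZ_1$ is a subquotient of $H^*(\widetilde D)$, so it is finite-dimensional.

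We claim that $\AJ(y)=0$ for all $y\in\cZ_1$. Put $V=H^{2d+11}(\Mbar_{g,n})(d+6)$. By hypothesis, the irreducible Hodge structure $\sS$ injects into $V/\operatorname{im}j_*$. Its Hodge types do not occur in $H^1(T)(1)$, so it also injects into $V/(\operatorname{im}j_*+\operatorname{im}\Psi_*)$. The object $V$ of $\mathcal R$ is semisimple, because it has a Galois-equivariant polarization. Hence there is a morphism $V\to\sS$ in $\mathcal R$ that is left inverse to $\Gamma_*$ and kills the images of $j_*$ and $\Psi_*$. Applying it to the Abel--Jacobi image of \eqref{eq:relation} proves the claim.

Suppose now that the Griffiths group is finite-dimensional. Then $\cZ/\cZ_0$ is finite-dimensional, and hence so is $\cZ/\cZ_1$. The latter is spanned by cycles defined over some number field $L\supseteq\QQ(i)$, so $\Gal(\Qbar/L)$ acts trivially on it. Choose a prime $q$ that splits completely in $L$, and a Frobenius element $\sigma\in\Gal(\Qbar/L)$ at a prime above $q$. Let $f$ be prime to $q$, and let $E=\CC/\ZZ[fi]$. By the theory of complex multiplication, $E^\sigma\cong\CC/\mathfrak a$ for an ideal $\mathfrak a\subseteq\ZZ[fi]$ of index $q$. Such an ideal has the form $\ZZ q+\ZZ(r+fi)$, with $0<r<q$ and $q\mid r^2+f^2$. Thus
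\[
y=z(E,fi)-\sigma z(E,fi)
\]
is a cycle as in Lemma~\ref{lem:heegner}. It lies in $\cZ_1$, so $\AJ(y)=0$ for every such $f$, which contradicts the lemma. This proves the first assertion.

For the second, suppose that $\CH^{d+11}((\M_{g,n})_\CC)$ is countable. There are uncountably many complex points of $\Mbar_{1,11}$ that are generic and mutually independent over $\Qbar$, so two of them have the same image under $\Gamma_*$. Together they form a generic point of $\Mbar_{1,11}\times\Mbar_{1,11}$. Rational Chow groups inject under field extension, so by spreading out there is a dense open subset $U\subseteq\Mbar_{1,11}\times\Mbar_{1,11}$ such that
\[
\mathrm{pr}_1^*\Gamma-\mathrm{pr}_2^*\Gamma=0\qquad\text{in }\CH^{d+11}(U\times\M_{g,n}).
\]
The K\"unneth component of this class in $H^{11}(U)\otimes H^{2d+11}(\M_{g,n})$ is a nonzero multiple of
\[
\alpha\otimes\Gamma_*\overline\omega_\Delta-\overline\alpha\otimes\Gamma_*\omega_\Delta,\qquad\alpha=\mathrm{pr}_1^*\omega_\Delta-\mathrm{pr}_2^*\omega_\Delta .
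\]
The classes $\Gamma_*\omega_\Delta$ and $\Gamma_*\overline\omega_\Delta$ are linearly independent on $\M_{g,n}$, so $\alpha=0$ in $H^{11}(U)$. But $\alpha$ is a nonzero holomorphic form on a smooth proper stack, and such a form has nonzero class on every dense open subset. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g\geq 2$, Theorem~\ref{thm:odd} with $F=\Delta$ shows that Proposition~\ref{prop:criterion} applies to the bielliptic correspondence, for which $d=g+m-1$. For $g=1$, we apply the proposition with $d=0$ to pullback under the forgetful map $\Mbar_{1,n}\to\Mbar_{1,11}$. The pullback of $\omega_\Delta$ is a nonzero holomorphic form, so its class on $\M_{1,n}$ is nonzero.
\end{proof}

\end{document}
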